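# A bootstrap for nonlinear time series with the accuracy of the i.i.d. bootstrap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a model-free resampling scheme for mixing vector time series. It is the stationary bootstrap with block probabilities obtained from a linear system. The pseudo-series reproduces the estimated cumulant spectra of every order up to any fixed $K$. For studentized smooth functions of sample moments, it estimates one-sided probabilities with error $n^{-1}$ and symmetric probabilities with error $n^{-3/2}$, and its symmetric confidence intervals have coverage error $n^{-2}$, all up to logarithmic factors. These are the rates of Efron's bootstrap for independent data.

## 1. Introduction

Krampe, Kreiss and Paparoditis (2018) generate a pseudo-series whose spectral density is a given estimate. Their method is univariate and reproduces second-order structure. They establish first-order validity for means and, for linear processes, for autocovariance statistics. This leaves two basic questions.

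1. Can a pseudo-series reproduce the estimated spectra of higher orders, for a multivariate nonlinear process?
2. Can a model-free bootstrap for time series be as accurate as the bootstrap for independent data?

The accuracy gap in the second question is a main theme of the survey by Härdle, Horowitz and Kreiss (2003). We answer both questions positively. The table compares our rates with the best previous ones that I know of.

| Method | Processes | One-sided probability | Symmetric probability | Symmetric coverage |
|---|---|---|---|---|
| Efron's bootstrap (Hall 1992) | i.i.d. | $n^{-1}$ | $n^{-3/2}$ | $n^{-2}$ |
| Block bootstrap (Götze and Künsch 1996; Hall, Horowitz and Jing 1995; Zvingelis 2003) | mixing | about $n^{-3/4}$ | $n^{-6/5}$ | $n^{-5/4}$ |
| Markov bootstrap (Horowitz 2003) | nearly Markov, very smooth transition density | $n^{-1+\epsilon}$ | $n^{-3/2+\epsilon}$ | $n^{-3/2+\epsilon}$ |
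| **This paper**, up to logarithms | mixing, (A1)–(A4) below | $n^{-1}$ | $n^{-3/2}$ | $n^{-2}$ |

Rates close to the i.i.d. ones are also known for linear autoregressions (Choi and Hall 2000) and for Markov chains with a known atom (Bertail and Clémençon 2006). Andrews (2004) approaches them by altering the statistic so that it has join points of its own. More recent general schemes give first-order validity (Meyer, Paparoditis and Kreiss 2020) or error $o_P(n^{-1/2})$ (La Vecchia, Moor and Scaillet 2023). Lahiri (2010) proves Edgeworth expansions of all orders for the studentized statistic itself.

Our scheme fits no model and leaves the statistic unchanged. The same pseudo-series serves all the statistics considered.

**The idea.** Joining independent blocks of mean length $\ell$ creates a bias of order $1/\ell$. For geometric block lengths, this damage is a diagonal operator on Boolean cumulants, so it can be inverted in advance. On a block of length $L$, the required change of law has size only $\sqrt L/\ell$ in $L^2$. It can therefore be made by slightly reweighting the observed blocks. With the bias removed, $\ell$ can be polylogarithmic. The main tool is a dimension-free lower bound for the variance of polynomials of a dependent process (Proposition 4).

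## 2. The method and the results

### Assumptions and conventions

Let $(X_t)_{t\in\mathbb Z}$ be strictly stationary in $\mathbb R^d$, with strong mixing coefficients $\alpha(h)$. We observe $X_1,\dots,X_n$. Fix an integer $K$, and let $v(x)$ be the vector of monomials of degrees $1,\dots,K$ in $x\in\mathbb R^d$. Let $\mu$ be the conditional law of $X_0$ given $(X_t)_{t\ne0}$. For some $a\in(0,1]$, consider the following conditions.

* **(A1)** $E\exp(|X_0|^a)<\infty$.
* **(A2)** $\alpha(h)\le C\exp(-h^a)$.
* **(A3)** Almost surely, $\limsup_{|\lambda|\to\infty}|\int e^{i\lambda\cdot v}\,d\mu|<1$.
* **(A4)** For each $h$ there is a probability measure $\mu_h$, depending only on $(X_t)_{0<|t|\le h}$, with $E\|\mu-\mu_h\|_{TV}\le C\exp(-h^a)$.

Conditions (A3) and (A4) are versions of the conditional Cramér and approximate Markov conditions of Götze and Hipp (1983). By van der Corput's lemma, (A3) holds for every $K$ if $\mu$ almost surely has a nonzero absolutely continuous part. Section 8 gives examples.

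The tuning parameters are integers $M,\ell$ with
$$(\log n)^{C_0}\le M\le \ell=n^{o(1)},$$
where $C_0$ is a sufficiently large constant. Put $q=1-1/\ell$ and $L_0=\lceil\ell^{3/2}\rceil$.

Constants $C,c>0$ do not depend on $n$. **The symbol $\Lambda$ denotes a power $\ell^C$ whose exponent may change from line to line.** Thus $\Lambda=n^{o(1)}$. A quantity is *negligible* if it is $O(n^{-A})$ for every $A$. For example, $\exp(-cM^a)$ and $\exp(-c\sqrt\ell)$ are negligible. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability. Throughout, $n$ is large.

### Boolean cumulants

A *functional* is a linear form $P$ on the polynomials of degree at most $K$ in $(x_t)_{t\in\mathbb Z}$, with $P1=1$. It need not be positive.

Write a nonconstant monomial as $u=u_1\cdots u_k$, where $u_j$ is a nonconstant monomial in $x_{t_j}$ and $t_1<\dots<t_k$. Its *span* is $\operatorname{sp}u=t_k-t_1$. For $A\subset\{1,\dots,k-1\}$, let $u|A$ be the set of pieces obtained by cutting $u$ after each $u_j$ with $j\in A$. The *Boolean cumulants* $B$ of $P$ (Speicher and Woroudi 1997) are defined by the mutually inverse formulas
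$$Pu=\sum_A\prod_{u'\in u|A}B(u'),\qquad B(u)=\sum_A(-1)^{|A|}\prod_{u'\in u|A}Pu'. \tag{1}$$
Any choice of the numbers $B(u)$ defines a functional.

Let $\beta$ be an array indexed by the monomials of degree at most $K$ and span at most $M$, modulo translation. It has at most $\Lambda$ entries. Extend it by zero to larger spans, and let $E_\beta$ be the functional with Boolean cumulants $\beta$. By (1), $E_\beta$ factorizes across every time gap longer than $M$.

Let $\beta_0$ be the array of true Boolean cumulants. Let $\hat\beta$ be obtained from (1) by replacing each $Pu'$ with the average of the translates of $u'$ in the sample. For $K=2$, $E_{\hat\beta}$ encodes the sample mean and a truncated spectral density estimate. In general it encodes estimates of the cumulant spectra up to order $K$. Put
$$\mathcal B=\{\beta:|\beta-\beta_0|_\infty\le n^{-1/4}\}.$$

### The calibrated stationary bootstrap

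The input is a target array $\beta$, normally $\hat\beta$.

1. Let $Q$ be the functional with Boolean cumulants $q^{-\operatorname{sp}u}\beta(u)$.
2. For each $L\le L_0$, consider the $N_L=n-L+1$ blocks $X^{(i)}=(X_i,\dots,X_{i+L-1})$. Let $\pi_L$ be the solution of least Euclidean norm of
$$\sum_i\pi_{L,i}\,f(X^{(i)})=Qf\quad\text{for all polynomials $f(x_1,\dots,x_L)$ of degree}\le K. \tag{2}$$
3. Cut each edge $(t,t+1)$ of $\mathbb Z$ independently with probability $1/\ell$. Fill the resulting segments independently, giving a segment of length $L$ the block $X^{(i)}$ with probability $\pi_{L,i}$.

If $L>L_0$, or if Step 2 does not give a probability vector, use a uniformly chosen block of the circularly wrapped data. The result $X^*$ is strictly stationary given the data. Write $P^*,E^*$ for its conditional law and expectation. Computing the weights takes $O(n\Lambda)$ operations.

With uniform weights this is the stationary bootstrap of Politis and Romano (1994). Step 2 is calibration in the sense of Deville and Särndal (1992).

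**Theorem 1 (realization).** *Assume (A1)–(A3). W.o.p., the following hold simultaneously for all $\beta\in\mathcal B$.*

*(a) For every $L\le L_0$, system (2) is solvable and $\max_i|N_L\pi_{L,i}-1|\le\ell^{-1/5}$.*

*(b) For every monomial $u$ of degree at most $K$, of any span, $|E^*u(X^*)-E_\beta u|\le Ce^{-c\sqrt\ell}$.*

*Moreover, w.o.p. $|\hat\beta-\beta_0|_\infty\le\Lambda n^{-1/2}$, and for $\beta=\hat\beta$ all cumulant spectra of $X^*$ of order at most $K$ are uniformly within $\Lambda n^{-1/2}$ of those of $X$.*

### Studentized statistics

Let $Y_t=g(X_t,\dots,X_{t+m})$, where $g$ is a fixed vector of polynomials of degree at most $r$. Let $\theta=H(EY_1)$, with $H$ real-valued and $C^\infty$ near $EY_1$. Assume
$$\sigma^2=\nabla H(EY_1)'\sum_h\operatorname{Cov}(Y_0,Y_h)\,\nabla H(EY_1)>0.$$
This covers means, auto- and cross-correlations, Yule–Walker, least squares and instrumental variable estimators, and impulse responses of fitted vector autoregressions. The fitted models may be misspecified.

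Let $N=n-m$ and $\bar Y=N^{-1}\sum_{t\le N}Y_t$. Take $\ell\ge M+m$ and any even flat-top lag window with $|w_h|\le1$, $w_h=1$ for $|h|\le M+m$, and $w_h=0$ for $|h|>\ell$. Define
$$\hat\Omega=\frac1N\sum_{s,t=1}^Nw_{s-t}(Y_s-\bar Y)(Y_t-\bar Y)',\qquad 
T=\frac{\sqrt N\,(H(\bar Y)-\theta)}{\{\nabla H(\bar Y)'\hat\Omega\,\nabla H(\bar Y)\}^{1/2}},$$
with $T=0$ when this is undefined. Let $T^*$ be the same expression computed from $X_1^*,\dots,X_n^*$, generated with $\beta=\hat\beta$, and with $\theta$ replaced by $H(E_{\hat\beta}Y_1)$.

**Theorem 2 (accuracy).** *Assume (A1)–(A4) with $K\ge10r$.*

*(a) W.o.p., $\ \sup_x|P^*(T^*\le x)-P(T\le x)|\le\Lambda n^{-1}$.*

*(b) W.o.p., $\ \sup_x|P^*(|T^*|\le x)-P(|T|\le x)|\le\Lambda n^{-3/2}$.*

*(c) Fix $\tau\in(0,1)$, and let $\hat x$ and $\hat z$ be the bootstrap $\tau$-quantiles of $T^*$ and $|T^*|$. Then*
$$P(T\le\hat x)=\tau+O(\Lambda n^{-1}),\qquad P(|T|\le\hat z)=\tau+O(\Lambda n^{-2}).$$

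*(d) The exponent in (a) is optimal. Already for the mean, no estimator of the distribution function of $T$ has uniform error $o_P(n^{-1})$ for every process satisfying the assumptions.*

For polylogarithmic $\ell$, the factor $\Lambda$ is polylogarithmic. The choice $M=\lceil e^{(\log\log n)^2}\rceil$, $\ell=2M$ requires no knowledge of the process and gives the same rates up to a factor $n^{o(1)}$.

## 3. Cumulant bounds

Call a stationary process $\xi$, whose law may depend on $n$, *tame* if $\|\xi_0\|_p\le\Lambda p^C$ for all $p\ge1$ and $\alpha_\xi(h)\le C\exp(-(h/\Lambda)^a)$.

The process $X$ is tame. W.o.p. $\max_{t\le n}|X_t|\le\ell$, and then $X^*$ is tame given the data. Indeed, it is bounded by $\ell$, and its mixing coefficients are at most $Ce^{-h/(2\ell)}$. To see the latter, note that outside an event of this probability both halves of $[0,h]$ contain a cut. The past up to $0$ and the future from $h$ are then determined by disjoint sets of independent random choices.

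The next estimate is of a classical type (Saulis and Statulevičius 1991).

**Lemma 3.** *Let $\xi$ be tame and $R\le\Lambda$. Let $Z_{j,t}$ be functions of $(\xi_t,\dots,\xi_{t+R})$ with $\|Z_{j,t}\|_p\le\Lambda p^C$. For all $k\ge2$ and all $t_1$,*
$$\sum_{t_2,\dots,t_k}(1+\operatorname{diam}\{t_j\})^2\,|\operatorname{cum}(Z_{1,t_1},\dots,Z_{k,t_k})|\le(\Lambda k^C)^k. \tag{3}$$
*For the coordinates of $X$ itself, $\Lambda$ can be replaced by a constant. The sums $S_j=n^{-1/2}\sum_{t=1}^n(Z_{j,t}-EZ_{j,t})$ satisfy*
$$|\operatorname{cum}(S_1,\dots,S_k)|\le(\Lambda k^C)^kn^{1-k/2},\qquad P(|S_j|>\Lambda)\le e^{-\ell}. \tag{4}$$

*Proof.* Split the variables at the largest gap between consecutive times, of length $h$. The cumulant would vanish if the two groups were independent. In the formula expressing a cumulant through moments, the coefficients have absolute sum at most $k^k$. Apply Davydov's inequality $|\operatorname{Cov}(U,V)|\le8\alpha^{1/2}\|U\|_4\|V\|_4$ to each moment. With $\alpha_\xi(0)=1$, this gives
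$$|\operatorname{cum}|\le Ck^{k+1}\alpha_\xi((h-R)_+)^{1/2}\prod_j\|Z_{j,t_j}\|_{4k}. \tag{5}$$
At most $(2kh+1)^{k-1}$ tuples have largest gap $h$, and their diameters are at most $kh$. Summing over $h$ proves (3), and hence the first bound in (4). Expressing moments through cumulants gives $\|S_j\|_k\le\Lambda k^C$ for even $k$. Markov's inequality with $k=2\ell$ gives the second bound. ∎

## 4. A dimension-free norm equivalence

Define
$$\zeta=\inf_{\lambda\ne0}\frac{1-|\int e^{i\lambda\cdot v}d\mu|}{\min(1,|\lambda|^2)},$$
and let $\zeta_t$ be its translate to time $t$. Then $\zeta>0$ almost surely. Indeed, (A3) excludes modulus one at any $\lambda\neq0$, because the modulus would then be one at all integer multiples of $\lambda$. Hence the covariance matrix of $v$ under $\mu$ is positive definite. Taylor's formula handles small $\lambda$, and compactness and (A3) handle the rest. Letting $\lambda\to0$ along a line also gives
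$$\operatorname{Var}_\mu(\lambda\cdot v)\ge2\zeta|\lambda|^2. \tag{6}$$

An *index* is a pair consisting of a time and a coordinate. For a tuple $I$ of indices, the *Wick product* $:\!x_I\!:$ is the corresponding derivative at $z=0$ of the formal series $e^{z\cdot x}/Ee^{z\cdot X}$. Wick products are differentiated in $x$ like ordinary monomials.

We use the diagram formula (Giraitis and Surgailis 1986). Arrange $I_1,\dots,I_p$ as the rows of a table. Then $E\prod_j:\!X_{I_j}\!:$ is the sum, over partitions of the table in which every block meets at least two rows, of the product of the cumulants of the blocks.

Every polynomial has a unique expansion $f=\sum_If_I:\!x_I\!:$ with $f_I$ symmetric in the entries of $I$. Put $\|f\|_W^2=\sum_If_I^2$, and write $\|f\|_p$ for the $L^p$ norm of $f(X)$.

**Proposition 4.** *Assume (A1)–(A3). For all polynomials $f$ of degree at most $K$, in any number of variables, and all $p\ge2$,*
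$$c\|f\|_W\le\|f\|_2\le\|f\|_p\le Cp^C\|f\|_W.$$

For $K=1$, the lower bound says that the spectral density is bounded away from zero. Proposition 4 is the nonlinear counterpart of that property.

*Proof of the upper bound.* Let $p$ be even and expand $Ef^p$ by the diagram formula. There are at most $(Cp)^{Cp}$ diagrams. Fix one. Fix also the coordinate labels and the relative times within each block. What remains is a sum of $\prod_j|f_{I_j}|$ over one position variable per block.

Each variable occurs in at least two factors, and $I_j$ is an injective function of the variables occurring in it. Sum out the variables one at a time, using Hölder's inequality and $\|\cdot\|_{\ell^k}\le\|\cdot\|_{\ell^2}$ for $k\ge2$. This bounds the sum by $\|f\|_W^p$. By (3), summing the cumulants over relative times and labels costs another factor $(Cp)^{Cp}$.

*Proof of the lower bound.* We use induction on the degree, degree zero being trivial. Constants are orthogonal to the other Wick products, so assume $f_\emptyset=0$.

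*Step 1: a single time.* Fix $t$ and write $f=f_0+h\cdot v(x_t)$, where $f_0$ and $h$ do not involve $x_t$. The components of $h$ have smaller degree. The induction hypothesis and the upper bound give $E|h|^4\le C(E|h|^2)^2$. Hence, for a small constant $\epsilon>0$,
$$E[|h|^2;\zeta_t<\epsilon]\le CP(\zeta<\epsilon)^{1/2}E|h|^2\le\tfrac12E|h|^2.$$
By (6), $\|f\|_2^2\ge2E[\zeta_t|h|^2]\ge\epsilon E|h|^2$.

For each coordinate derivative $\partial$ at time $t$, it follows that $\|\partial f\|_2\le C\||h|\|_4\le C\|f\|_2$. Applying the induction hypothesis to $\partial f$ yields
$$\sum_{I\text{ containing time }t}f_I^2\le C\|f\|_2^2. \tag{7}$$

*Step 2: localization.* We adapt the IMS localization formula from the theory of Schrödinger operators. Let $b$ be a large integer. For $y\in b\mathbb Z$ and $I\neq\emptyset$, put
$$\rho_y(I)=\big(1-\operatorname{dist}(y,\text{times of }I)/b\big)_+,\qquad \chi_y(I)=\rho_y(I)\Big/\Big(\sum_{y'}\rho_{y'}(I)^2\Big)^{1/2}.$$
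At most $2K$ of the $\rho_y(I)$ are nonzero, and one of them is at least $1/2$. If $\delta(I,J)$ is the Hausdorff distance between the time sets of $I$ and $J$, then
$$\sum_y\chi_y(I)^2=1,\qquad\sum_y(\chi_y(I)-\chi_y(J))^2\le C\delta(I,J)^2/b^2.$$

Let $f^y$ have Wick coefficients $\chi_y(I)f_I$. Every tuple occurring in $f^y$ contains a time within $b$ of $y$. Applying (7) to each $f^y$ gives
$$\|f\|_W^2=\sum_y\|f^y\|_W^2\le Cb\sum_y\|f^y\|_2^2. \tag{8}$$

Put $\Gamma(I,J)=E[:\!X_I\!:\,:\!X_J\!:]$. In its diagram formula every block meets both rows, so $\delta(I,J)$ is at most the largest diameter of a block. Thus (3) gives $\sup_I\sum_J|\Gamma(I,J)|\,\delta(I,J)^2\le C$. By the Schur test,
$$\sum_y\|f^y\|_2^2=\sum_{I,J}f_If_J\Gamma(I,J)\Big(1-\tfrac12\sum_y(\chi_y(I)-\chi_y(J))^2\Big)\le\|f\|_2^2+Cb^{-2}\|f\|_W^2.$$
Together with (8), this gives $\|f\|_W^2\le Cb\|f\|_2^2+Cb^{-1}\|f\|_W^2$. Choose $b\ge2C$. ∎

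Let $|f|_\infty$ be the largest absolute monomial coefficient of $f$. The changes of basis between monomials and Wick products have bounded entries. So, for polynomials of degree at most $K$ in at most $\Lambda$ variables,
$$|f|_\infty/\Lambda\le\|f\|_2\le\Lambda|f|_\infty. \tag{9}$$

## 5. Proof of Theorem 1

**Step 1: the required change of law is small.** Let $B$ denote the true Boolean cumulants. In the second formula of (1), pair the sets $A$ that differ only at the largest gap of $u$. Davydov's inequality gives
$$|B(u)|\le C\exp(-c(\operatorname{sp}u)^a).$$
In particular, $E_{\beta_0}u-Eu(X)$ is negligible uniformly in $u$. It is zero when $\operatorname{sp}u\le M$.

Let $Q_0$ be the functional $Q$ for the target $\beta_0$, with Boolean cumulants $B_0$. We have $q^{-s}-1\le Cs/\ell$ for $s\le M$, and $\exp(-cM^a)$ is negligible. Therefore, for all $u$,
$$|B_0(u)-B(u)|\le C\ell^{-1}\exp(-c(\operatorname{sp}u)^a).$$

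We transfer this bound to ordinary cumulants. The ordinary cumulant of a functional at a tuple $I$ is a polynomial, with bounded degree and coefficients, in the Boolean cumulants of the divisors of $x_I$. Suppose $I$ contains distinct times, and consider its largest gap. If all Boolean cumulants straddling that gap are set to zero, the functional factorizes and this polynomial vanishes. Hence each of its terms contains a straddling factor, whose span is at least $\operatorname{diam}(I)/K$.

The difference $D(I)$ between the ordinary cumulants of $Q_0$ and $E$ therefore satisfies
$$|D(I)|\le C\ell^{-1}\exp(-c(\operatorname{diam}I)^a).$$
Over the tuples with times in $[1,L]$, where $L\le L_0$, the Euclidean norm of $D$ is thus at most $C\sqrt L/\ell\le C\ell^{-1/4}$.

Expanding $Q_0e^{z\cdot x}/Ee^{z\cdot X}$ to degree $K$ shows that
$$Q_0(:\!x_I\!:)=\sum_{\text{partitions of }I}\ \prod_{\text{blocks }J}D(J).$$
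Over nonempty tuples in $[1,L]$, this array also has Euclidean norm at most $C\ell^{-1/4}$. Since $Ef=f_\emptyset$, Cauchy–Schwarz and Proposition 4 give
$$|Q_0f-Ef|\le C\ell^{-1/4}\|f\|_2\qquad(f\in\mathcal P_L),$$
where $\mathcal P_L$ is the space of polynomials in (2).

Hence there is $\psi_0\in\mathcal P_L$ with $E[\psi_0f]=Q_0f-Ef$ on $\mathcal P_L$ and $\|\psi_0\|_2\le C\ell^{-1/4}$. Use Proposition 4 with $p=2\lceil\log^2n\rceil$, Markov's inequality and a union bound. If $C_0$ is large enough, then w.o.p.
$$\max_{L\le L_0}\max_i|\psi_0(X^{(i)})|\le C(\log n)^C\ell^{-1/4}\le\tfrac12\ell^{-1/5}. \tag{10}$$

**Step 2: the weights.** Let $P_n$ denote the average over the blocks of length $L$. By (4), w.o.p. $|P_nu-Eu|\le\Lambda n^{-1/2}$ for all $L\le L_0$ and all monomials of degree at most $2K$. The same argument and (1) give $|\hat\beta-\beta_0|_\infty\le\Lambda n^{-1/2}$. By (9),
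$$P_nf^2\ge\tfrac12\|f\|_2^2\qquad(f\in\mathcal P_L). \tag{11}$$

So there is a unique $\psi\in\mathcal P_L$ with $P_n(\psi f)=Qf-P_nf$ on $\mathcal P_L$. The vector
$$\pi_{L,i}=(1+\psi(X^{(i)}))/N_L$$
solves (2). It has least norm because it lies in the span of the constraint vectors. Uniformly in $\beta\in\mathcal B$,
$$P_n((\psi-\psi_0)f)=(Q-Q_0)f-(P_n-E)((1+\psi_0)f)=O(\Lambda n^{-1/4})\|f\|_2.$$
Take $f=\psi-\psi_0$, and use (11), (9) and $\max_{t\le n}|X_t|\le\ell$. This gives $\max_i|(\psi-\psi_0)(X^{(i)})|\le\Lambda n^{-1/4}$. With (10), part (a) follows.

**Step 3: cutting restores the target.** Fix a monomial $u$ and condition on the cuts. Except with probability $Ce^{-\sqrt\ell/2}$, all segments meeting $u$ have length at most $L_0$. The conditional expectation of $u(X^*)$ is then $\prod Qu'$, taken over the pieces $u'$ into which the cuts divide $u$.

Expand each factor by (1). The term $\prod_{u'\in u|A}q^{-\operatorname{sp}u'}\beta(u')$ occurs exactly when no piece of $u|A$ is cut. This has probability $\prod_{u'\in u|A}q^{\operatorname{sp}u'}$. Averaging over the cuts gives
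$$\sum_A\prod_{u'\in u|A}\beta(u')=E_\beta u.$$
The exceptional cuts contribute at most $C\ell^Ke^{-\sqrt\ell/2}$. This proves (b).

Finally, take $\beta=\hat\beta$. All moments, and hence all cumulants, of $X^*$ and $X$ of order at most $K$ differ by at most $\Lambda n^{-1/2}$. Modulo translation, at most $\Lambda$ tuples have diameter at most $\ell^2$. By (5), the remaining cumulants have negligible absolute sum for both processes. Summing the Fourier series proves the statement about spectra. ∎

## 6. An Edgeworth expansion for both processes

Now assume (A4) as well. In this section $\xi$ is either $X$, or $X^*$ given the data. In the second case, all bounds hold with nonrandom constants on a single event of overwhelming probability.

Put $R=2\ell$. A *local form* is a polynomial in $x_1,\dots,x_n$ such that:

* its degree is at most $K$, its coefficients are $O(\Lambda)$, and its monomials have span at most $R$;
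* the coefficient of a monomial is unchanged by translation, as long as its times stay in $(R,n-R]$.

A *normalized sum* is a variable $n^{-1/2}(f(\xi)-Ef(\xi))$ with $f$ a local form. Normalized sums satisfy (4). Below, $S$ is a vector of a fixed number of normalized sums. Its covariance matrix may be singular.

**Lemma 5.** *If $1\le t\le n^2$, $|\eta|\le\Lambda t$ and $\operatorname{Var}(\eta\cdot S)\ge t^2/4$, then*
$$|Ee^{i\eta\cdot S}|\le\exp(-\min(t^2,n)/\Lambda)+\text{negligible}.$$

*Proof.* Write $\eta\cdot S=f(\xi)$. Let $b$ be the largest absolute coefficient of a nonconstant monomial of $f$ with times in $(R,n-R]$. By Lemma 3, these monomials contribute variance at most $\Lambda nb^2$. There are at most $\Lambda$ other monomials, and they contribute at most $\Lambda t^2/n$. Hence
$$t/(\Lambda\sqrt n)\le b\le\Lambda t/\sqrt n.$$

Choose at least $n/\Lambda$ sites $j$ in $(2R,n-2R]$, spaced $3R$ apart. Then
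$$f=f_0+\sum_jh_j\cdot v(x_j),$$
where $f_0$ and the $h_j$ involve none of the chosen sites. Each $h_j$ is a vector of polynomials in $(x_s)_{0<|s-j|\le R}$. By translation invariance, its largest absolute coefficient is $b$. It suffices to gain a factor $1-\min(1,b^2)/\Lambda$ at each chosen site.

*The process $X$.* Let $\varphi_j$ be the integral of $e^{ih_j\cdot v}$ against the translate of $\mu_R$ to $j$. It involves no chosen site. Condition on all variables except $X_j$, for one chosen $j$ after another, and use (A4). This replaces each factor $e^{ih_j\cdot v(X_j)}$ by $\varphi_j$ at negligible total cost. By (A2), up to negligible errors,
$$|Ee^{if}|\le E\prod_j|\varphi_j|=\prod_jE|\varphi_j|.$$
By (A4) again, up to a negligible error,
$$E|\varphi_j|\le1-E[\zeta_j\min(1,|h_j|^2)].$$
Proposition 4, (9) and the Paley–Zygmund inequality give $P(|h_j|\ge b/\Lambda)\ge c_1>0$. Choose a constant $\epsilon>0$ with $P(\zeta<\epsilon)\le c_1/2$. The last expectation is then at least $\min(1,b^2)/\Lambda$, as required.

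*The process $X^*$.* We first show that w.o.p.
$$\Big|\sum_{k}\pi_{1,k}e^{i\lambda\cdot v(X_k)}\Big|\le1-c\min(1,|\lambda|^2)\qquad(|\lambda|\le n^4). \tag{12}$$
Since $\pi_{1,k}\ge1/(2n)$, it is enough to treat uniform weights. For $|\lambda|$ below a small constant, use Taylor's formula: w.o.p. the sample covariance of $v(X_k)$ is bounded below and its fourth moments are bounded. For larger $|\lambda|$, the true characteristic function has modulus at most $1-E\zeta\cdot\min(1,|\lambda|^2)$. Applying (4) on a net of mesh $1/n$ shows that the empirical one is uniformly within $\Lambda n^{-1/2}$ of it. This proves (12).

Call a chosen site $j$ *isolated* if $[j-R,j-1]$, $\{j\}$ and $[j+1,j+R]$ are all segments. These events are independent, and each has probability $\ell^{-4}q^{2R-2}\ge1/\Lambda$.

Given the cuts, the two blocks beside an isolated site are independent draws from $\pi_R$. By Theorem 1(a), (11) and (9), the Gram matrix of the monomials of degree at most $K$ under $\pi_R$ has least eigenvalue at least $1/\Lambda$. The same holds for its Kronecker square. Thus the conditional mean of $|h_j|^2$ is at least $b^2/\Lambda$. Also $|h_j|\le\Lambda b\le n^4$. So the conditional mean of $\min(1,|h_j|^2)$ is at least $\min(1,b^2)/\Lambda$.

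Integrate first over the values at the isolated sites, using (12). This gives
$$|E^*e^{if}|\le E^*\prod_{j\text{ isolated}}\big(1-c\min(1,|h_j|^2)\big).$$
Now integrate over the neighbouring blocks, and then over the cuts. By independence, each chosen site contributes the required factor. ∎

Call a polynomial *admissible* if it has the form
$$G=\sum_{j=1}^4n^{-(j-1)/2}G_j,$$
where $G_j$ is homogeneous of degree $j$ with coefficients $O(\Lambda)$. For $\kappa=(\kappa_1,\dots,\kappa_5)$, put $\Delta(z)=\sum_{k\le5}\kappa_kz^k/k!-z^2/2$. Let $\Psi(\cdot\,;\kappa)$ be the function that vanishes at $-\infty$ and has Fourier–Stieltjes transform
$$e^{-t^2/2}\sum_{j=0}^3\Delta(it)^j/j!.$$

**Proposition 6.** *Let $G$ be admissible, with $\operatorname{Var}G_1(S)=1+O(\Lambda/n)$. Let $\kappa_k$ be the cumulants of $G(S)$. Then*
$$\sup_x|P(G(S)\le x)-\Psi(x;\kappa)|\le\Lambda n^{-2}.$$

*Proof.* **Cumulants.** We use the formula of Leonov and Shiryaev (1959). The joint cumulant of $k$ products is the sum, over partitions of all their factors that connect the $k$ rows, of the products of the cumulants of the blocks.

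Apply it to $k$ admissible polynomials in $S$. Singleton blocks vanish because $S$ is centred. By (4), a diagram with $J\le4k$ factors and blocks of sizes $k_1,\dots,k_b\ge2$ contributes at most $(\Lambda k^C)^kn^{-e/2}$, where
$$e=(J-k)+\sum_i(k_i-2)=2J-2b-k. \tag{13}$$
Thus $e\ge0$ and $e\equiv k\pmod 2$. Connectedness gives $b\le J-k+1$, so $e\ge k-2$. There are at most $(Ck)^{Ck}$ diagrams. Hence
$$\text{joint cumulants of order }k\ge2\text{ are at most }(\Lambda k^C)^kn^{1-k/2}\text{ in modulus}. \tag{14}$$
For $k=1$ we have $e\ge1$. For $k=2$, the diagrams with $e=0$ sum to $\operatorname{Var}G_1(S)$. Therefore $\kappa_1=O(\Lambda n^{-1/2})$ and $\kappa_2=1+O(\Lambda/n)$.

Let $\varphi(t)=Ee^{itG(S)}$ and $t_0=\ell^{C_1}$, where the constant $C_1$ is chosen in the next step.

**Frequencies $t_0\le|t|\le n^2$.** Put $\rho=n^{1/8}$. Let $\chi$ be a smooth compactly supported function equal to one on the unit ball, and set
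$$F(y)=\chi(y)\exp\{it(G-G_1)(\rho y)\}.$$
The polynomial $(G-G_1)(\rho y)$ has coefficients $O(\Lambda n^{-1/4})$, so the derivatives of $F$ of order $k$ are at most $C_k|t|^k$. Hence $F(y)=\int\hat F(\eta)e^{i\eta\cdot y}d\eta$ with
$$|\hat F(\eta)|\le C_k\min(1,|t|^k/|\eta|^k)\quad\text{for every }k.$$
Since $|S|\le\rho$ w.o.p., up to a negligible error
$$\varphi(t)=\int\hat F(\eta)\,E\exp\{itG_1(S)+i\eta\cdot S/\rho\}\,d\eta.$$
The region $|\eta|>|t|n^{1/16}$ contributes a negligible amount, because $k$ is arbitrary. The remaining region has polynomial volume, and on it $tG_1(S)+\eta\cdot S/\rho$ has variance at least $t^2/4$. By Lemma 5, $\varphi(t)$ is negligible if $C_1$ is large enough. The transform of $\Psi$ is also negligible in this range.

**Frequencies $|t|\le t_0$.** Let $p=2\lceil5t_0^2\rceil\le\Lambda$ and $A(z)=\sum_{k\le p}\kappa_kz^k/k!$. By (14), for complex $|z|\le2t_0$,
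$$A(z)=z^2/2+\Delta(z)+O(\Lambda|z|n^{-2}),\qquad|\Delta(z)|\le\Lambda|z|n^{-1/2}.$$
In particular $|A(z)|\le3t_0^2$. By Cauchy's estimate, the $k$-th Taylor coefficient of $e^A$ is at most $e^{3t_0^2}(2t_0)^{-k}$ in modulus. For $k\le p$ this coefficient equals $E[G(S)^k]/k!$.

Since $p$ is even, the remainder of the Taylor expansion of $\varphi$ after degree $p-1$ is at most $|t|^pE[G(S)^p]/p!$. Consequently
$$|\varphi(t)-e^{A(it)}|\le3e^{3t_0^2}\big(|t|/(2t_0)\big)^p,$$
which is $|t|$ times a negligible quantity. Expanding $e^{\Delta}$ now shows that $\varphi(t)$ is within $\Lambda|t|n^{-2}$ of the transform of $\Psi$.

The derivative $\Psi'$ is bounded. Esseen's smoothing inequality with cutoff $n^2$ completes the proof. ∎

Because $\Psi'$ is bounded, the expansion also holds for any variable that is w.o.p. within $\Lambda n^{-2}$ of $G(S)$.

## 7. Proof of Theorem 2

Call a function of $\beta\in\mathcal B$ *regular* if it and its partial derivatives of orders one and two are $O(\Lambda)$. Let $\Phi$ and $\phi$ be the standard normal distribution function and density.

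We show that there are polynomials $p_1(x;\beta)$, even in $x$, and $p_2(x;\beta)$, odd in $x$, such that uniformly in $x$
$$
\begin{aligned}
P(T\le x)&=\Phi(x)+\{n^{-1/2}p_1(x;\beta_0)+n^{-1}p_2(x;\beta_0)\}\phi(x)+O(\Lambda n^{-2}),\\
P^*(T^*\le x)&=\Phi(x)+\{n^{-1/2}p_1(x;\hat\beta)+n^{-1}p_2(x;\hat\beta)\}\phi(x)+O(\Lambda n^{-2})\quad\text{w.o.p.}
\end{aligned}\tag{15}
$$
The degrees are bounded. The coefficients may depend on $n$ and are regular.

We treat $(\xi,\beta)=(X,\beta_0)$ and $(X^*,\hat\beta)$ together. In both cases, Section 5 shows that the moments of $\xi$ of degree at most $K$ agree with $E_\beta$ up to negligible errors.

**Reduction to an admissible polynomial.** Put $W=(\bar Y,U,V)$, where
$$U=\frac1N\sum_{s,t}w_{s-t}Y_s,\qquad V=\frac1N\sum_{s,t}w_{s-t}Y_sY_t'.$$
The components of $nW$ are local forms of degree at most $2r$. So $S=\sqrt n(W-EW)$ is a vector of normalized sums. With $c_n=N^{-1}\sum_{s,t}w_{s-t}$,
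$$\hat\Omega=V-U\bar Y'-\bar YU'+c_n\bar Y\bar Y'.$$
Hence the squared denominator of the statistic is a smooth function $s^2(W)$.

Let $\omega=E_\beta W$ and $\nu=E_\beta Y_1$. Both are regular. The formal covariance $\operatorname{Cov}_\beta(Y_s,Y_t)$ vanishes when $|s-t|>M+m$, and $w_{s-t}=1$ otherwise. Since $E_\beta U=c_n\nu$, we obtain the exact identity
$$s^2(\omega)=\operatorname{Var}_\beta\big(\sqrt N\,\nabla H(\nu)'\bar Y\big). \tag{16}$$
This tends to $\sigma^2$ uniformly on $\mathcal B$.

The statistic equals $\sqrt n\,F(W)$, where
$$F(y)=(N/n)^{1/2}\{H(y_1)-H(\nu)\}/s(y)$$
and $y_1$ is the component corresponding to $\bar Y$. We have $F(\omega)=0$. Within distance $n^{-1/4}$ of $\omega$, all derivatives of $F$ of fixed order are $O(\Lambda)$. Also $EW-\omega$ is negligible, and $|S|\le\Lambda$ w.o.p.

By Taylor's formula, the statistic is w.o.p. within $\Lambda n^{-2}$ of $G(S)$, where $G$ is admissible and
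$$G_j(y)=D^jF(\omega)[y,\dots,y]/j!.$$
The coefficients of the $G_j$ are regular. By (16), the variance of $G_1(S)$ computed under $E_\beta$ is exactly one. So Proposition 6 applies.

**Dependence of the cumulants on $\beta$.** Since $K\ge10r$, the joint cumulants of $S$ of orders $2\le k\le5$ agree, up to negligible errors, with those computed under $E_\beta$. Under $E_\beta$, a joint cumulant of monomials vanishes if they split into two groups more than $M$ apart. Only $n\Lambda$ tuples of monomials remain. So each such cumulant of $S$ is $n^{1-k/2}$ times a regular function.

Now compute $\kappa_1,\dots,\kappa_5$ from the diagrams in (13). Those with $e\ge4$ contribute $O(\Lambda n^{-2})$. In the others, every block has size at most five. Therefore, with regular functions $r_k$ and up to errors $O(\Lambda n^{-2})$,
$$\kappa_k=n^{-1/2}r_k(\beta)\ \ (k=1,3,5),\qquad\kappa_2=1+n^{-1}r_2(\beta),\qquad\kappa_4=n^{-1}r_4(\beta).$$
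With these values, $\sum_{j=1}^3\Delta^j/j!$ is $n^{-1/2}$ times an odd polynomial plus $n^{-1}$ times an even polynomial, both with regular coefficients. The function with transform $(it)^ke^{-t^2/2}$ is $-\mathrm{He}_{k-1}(x)\phi(x)$, where $\mathrm{He}_{k-1}$ is the Hermite polynomial. This proves (15).

**Parts (a) and (b).** Subtract the two lines of (15), and use regularity and $|\hat\beta-\beta_0|_\infty\le\Lambda n^{-1/2}$. This gives (a).

For symmetric probabilities the even polynomial $p_1$ cancels. For $x\ge0$, what remains is
$$J(x;\beta)=2\Phi(x)-1+2n^{-1}p_2(x;\beta)\phi(x),$$
with error $O(\Lambda n^{-2})$. Subtracting again gives (b).

**Part (c).** By (a), $\hat x$ lies w.o.p. between the quantiles of $T$ at levels $\tau\pm\Lambda/n$. By (15), the atoms of $T$ have mass $O(\Lambda n^{-2})$. This proves the first assertion.

For the second we use the cancellation found by Hall in the independent case (see Hall 1992). Let $2\Phi(z)-1=\tau$ and $z(\beta)=z-p_2(z;\beta)/n$. Then $J(z(\beta);\beta)=\tau+O(\Lambda n^{-2})$, and $\partial_xJ\ge c$ near $z$. Hence $\hat z=z(\hat\beta)+O(\Lambda n^{-2})$ w.o.p.

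The array $\hat\beta$ is a polynomial function of at most $\Lambda$ unbiased sample moments. Linearize $p_2(z;\hat\beta)$ in these moments. This gives, w.o.p.,
$$\hat z=z_0-\epsilon S_0+O(\Lambda n^{-2}),\qquad z_0=z(\beta_0),\quad\epsilon=n^{-3/2},$$
where $S_0$ is a normalized sum.

Proposition 6 applies to $G^\pm=G(S)\pm\epsilon S_0$, viewed as admissible polynomials in $(S,S_0)$. So
$$P(|T|\le\hat z)=P(G^+\le z_0)-P(G^-\le-z_0)+O(\Lambda n^{-2}).$$

Compare the cumulants of $G^\pm$ with those of $G(S)$. The means are equal. The variances differ by $\pm\delta+O(\Lambda n^{-3})$, where
$$\delta=2\epsilon\operatorname{Cov}(G(S),S_0)=O(\Lambda n^{-3/2}).$$
By multilinearity and (14), the cumulants of orders three to five differ by $O(\epsilon\Lambda n^{-1/2})=O(\Lambda n^{-2})$. Therefore
$$P(G^\pm\le x)=P(T\le x)\mp\tfrac12\delta\,x\phi(x)+O(\Lambda n^{-2}).$$
The terms in $\delta$ cancel, because $x\phi(x)$ is odd. Thus
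$$P(|T|\le\hat z)=J(z_0;\beta_0)+O(\Lambda n^{-2})=\tau+O(\Lambda n^{-2}).$$

**Part (d).** Let the $X_t$ be i.i.d. gamma with shape $\gamma$ and scale one, and let $T$ be the studentized mean. All the assumptions hold. The variance estimate is positive w.o.p., so the classical Edgeworth expansion at zero gives
$$P(T\le0)=P(\bar X\le\gamma)+\text{negligible}=\tfrac12+\frac1{3\sqrt{2\pi n\gamma}}+O(n^{-3/2}).$$
An estimator of this probability with error $o_P(n^{-1})$ would give an estimator of $\gamma$ with error $o_P(n^{-1/2})$. In a regular parametric family this is possible only for a Lebesgue-null set of $\gamma$, by the almost-everywhere convolution theorem (van der Vaart 1998, Theorem 8.9). ∎

## 8. Examples and scope

The following processes satisfy (A3) and (A4) for every $K$. Both theorems apply to them whenever (A1) and (A2) hold.

**Markov processes** of any finite order with absolutely continuous finite-dimensional laws. Here $\mu$ has a density and depends on finitely many neighbours. The order need not be known and the transition density need not be continuous, so threshold autoregressions are included.

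**Hidden Markov models** with absolutely continuous emission laws and a hidden transition density bounded above and away from zero. Here $\mu$ is a mixture of emission laws. Condition (A4) follows from geometric forgetting of the smoother (Cappé, Moulines and Rydén 2005, Chapter 4).

**Linear processes**, causal or not, with geometrically decaying coefficients, positive spectral density, and innovation density $e^{-V}$ with $V'$ Lipschitz. Let $(b_t)$ be the inverse filter and put $e_t=\sum_{s\ne0}b_{t-s}X_s$. Shifting $X_0$ shifts the innovations along $(b_t)$, so $\mu$ has density proportional to
$$\exp\Big(-\sum_t\{V(e_t+b_tx)-V(e_t)\}\Big).$$
Restricting the sums $e_t$ to $|s|\le h$ changes the exponent by at most $|x|$ times a variable with geometrically small mean. Restricting also to $|x|\le h$ gives a measure $\mu_h$ satisfying (A4).

Our moment and Cramér conditions are stronger than those of Götze and Künsch (1996), and our moment functions $g$ are polynomial. The results are asymptotic. System (2) has polylogarithmic dimension when $\ell$ is polylogarithmic, but the exponent is large, and no claim is made about performance at moderate sample sizes.
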